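# Bisimulation invariance in the finite: converse, counting, and the Bodirsky–Macpherson–Thapper conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ω-categorical structure with a finite relational signature and a semilattice polymorphism has a polynomial-time constraint satisfaction problem. This was conjectured by Bodirsky, Macpherson and Thapper in 2011. The same proof gives a finite-model Janin–Walukiewicz theorem for homomorphism-closed properties invariant under two-way bisimulation. We also settle the counting version of the finite Janin–Walukiewicz theorem, left open by Colcombet, Doumane and Kuperberg. It holds on directed graphs, even for guarded second-order logic, and fails on undirected graphs.

## 1. Results

Janin and Walukiewicz [JW] proved that bisimulation-invariant monadic second-order logic (MSO) is the modal μ-calculus. Colcombet, Doumane and Kuperberg [CDK] proved this over finite graphs. They label vertices with maximal local information and show that only paths then need checking. We prove a principle of this kind when edges can be traversed in both directions, and another when successors are counted.

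### Constraint satisfaction

For a relational structure B, CSP(B) asks whether a given finite structure has a homomorphism to B. A *polymorphism* is a homomorphism Bⁿ → B. It is *totally symmetric* if its value depends only on the set of its arguments. A semilattice polymorphism yields totally symmetric polymorphisms of all arities.

For finite B, such polymorphisms imply tractability [JCG, FV, DP]. For general infinite B they do not even imply decidability [BMT], and neither does ω-categoricity alone [B21]. Bodirsky, Macpherson and Thapper [BMT] proved tractability when the number of orbits of n-element subsets grows subexponentially, by classifying those structures. They conjectured that ω-categoricity suffices. For related work on templates built over (ℚ,<), see [BK, BG].

**Theorem 1.** *Let B be ω-categorical, with finite relational signature and totally symmetric polymorphisms of all arities. Then CSP(B) is definable in least fixed-point logic. In particular, it is in P.*

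No growth, homogeneity or finite boundedness assumption is needed. Fixed-point logic cannot be replaced by Datalog, as (ℚ; x>y ∨ x>z) shows (see [BMT]).

### Converse modalities

Graphs are finite and pointed, and their vertices are coloured by finitely many propositions. On graphs, guarded second-order logic (GSO) is MSO with quantification over edge sets as well. Two-way bisimulation matches predecessors as well as successors. Pflueger, Marti and Kostylev [PMK] characterised the two-way invariant fragment of parameter-free monadic least fixed-point logic in the finite. We treat all of GSO, for homomorphism-closed properties.

**Theorem 2.** *For a class L of finite pointed graphs, possibly with several edge relations, the following are equivalent.*

1. *L is GSO-definable, invariant under two-way bisimulation, and closed under point-preserving homomorphisms.*
2. *L is defined by a formula built from propositions, ⊤, ⊥, ∧, ∨, forward and backward diamonds, and least and greatest fixed points.*

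### Counting

Two pointed graphs are *counting bisimilar* if their tree unravellings are isomorphic. The *graded μ-calculus* has modalities "at least k successors satisfy φ". In [CDK] the authors ask for the counting version of their theorem, noting that their proof lacks a counting bound. It was known for a local monadic fixed-point fragment of MSO [PTK].

**Theorem 3.** *A class of finite pointed directed graphs is GSO-definable and invariant under counting bisimulation if and only if it is definable in the graded μ-calculus. Hence the same holds with MSO in place of GSO.*

**Theorem 4.** *Some MSO-definable class of finite pointed undirected graphs is invariant under counting bisimulation but not definable in the graded μ-calculus.*

We do not settle the two-way problem without homomorphism closure, nor its analogue for guarded bisimulation.

## 2. Results used

**(T1)** A countable structure, possibly finite, is ω-categorical if and only if its automorphism group has finitely many orbits on k-tuples for every k. Every such structure is homomorphically equivalent to an ω-categorical structure in which all orbits of tuples are primitive positive (pp) definable [B07]. A countable structure maps homomorphically to an ω-categorical one if all its finite substructures do [B21].

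**(T2)** A nonempty GSO-definable class of finite structures that is closed under disjoint unions and inverse homomorphisms equals CSP(B) for some ω-categorical B [BKR].

**(T3)** Every ω-regular language has a deterministic parity automaton, and parity games are positionally determined. With a fixed number of priorities, the winning region is definable in least fixed-point logic. Alternating parity automata on graphs translate into μ-calculus formulas with the same literals and modalities [GTW].

**(T4)** Fix a quantifier rank. Graphs with k distinguished vertices have finitely many GSO types, and types compose under gluing along distinguished vertices. If sufficiently many graphs of one type are glued at a single vertex, adding another does not change the type. GSO definability is preserved under inverse MSO transductions of incidence structures. These facts also hold for multigraphs [CE].

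**(T5)** On rooted unordered trees, MSO and the graded μ-calculus are equally expressive [W, JL].

## 3. Proof of Theorems 1 and 2

### 3.1 Covers and a set function

A *cover* of a finite structure A is a finite structure A′ with a surjective homomorphism π: A′ → A that has the following lifting property. If t ∈ R^A and tᵢ = π(a′), then some t′ ∈ R^{A′} has π(t′) = t and t′ᵢ = a′. We use only this consequence of total symmetry:

**(D)** If some cover of A maps to B, then A maps to B.

To see that it follows, let h: A′ → B be a homomorphism and put S_a = h(π⁻¹(a)). For t ∈ R^A, let T ⊆ R^B be the set of h-images of the lifts of t. The i-th projection of T is S_{tᵢ}. Take a totally symmetric polymorphism of sufficiently large arity, and send a to its value on any tuple enumerating S_a. This is a homomorphism A → B.

From now on, B is ω-categorical, has finite signature, and satisfies (D). By (T1) we may assume that its orbits are pp-definable. The next lemma is the usual set-structure construction [FV, DP, BMT].

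**Lemma 5.** *There is a map r from nonempty finite subsets of B to B with the following property. For every pp-definable R ⊆ Bᵏ and nonempty finite T ⊆ R,*

$$r(T):=(r(\mathrm{pr}_1T),\dots,r(\mathrm{pr}_kT))\in R.$$

*Proof.* Let 𝒫(B) be the structure on the nonempty finite subsets of B whose R-tuples are the (pr₁T,…,prₖT), for nonempty finite T ⊆ R^B.

Let A be a finite substructure of 𝒫(B). It is covered by the structure on {(S,b) : S ∈ A, b ∈ S} in which relations hold componentwise, and this cover maps to B. By (D) and (T1), there is a homomorphism r: 𝒫(B) → B.

For a pp-formula, choose witnesses for each tuple of T. The sets of values taken by the variables satisfy every atom in 𝒫(B), including equalities. Now apply r. ∎

### 3.2 A cycle criterion

A *sort* is an orbit of tuples whose length is at most the maximal arity of B. A *link* from a sort O to a sort O′ is a nonempty pp-definable subset of O × O′. There are finitely many links.

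Links are invariant under automorphisms, so they project onto both sorts. They are therefore closed under composition, written left to right, and under converse, written g°. A link g from O to O *has a fixed point* if it contains some (a,a). It then contains every (a,a) with a ∈ O.

Lemma 5 gives the following rule.

**(S)** Let g be a link from O to O′, and let S ⊆ O and S′ ⊆ O′ be finite and nonempty. If every element of S has a g-successor in S′, and every element of S′ has a g-predecessor in S, then (r(S), r(S′)) ∈ g.

**Lemma 6.** *Let g be a link from a sort to itself.*

1. *If some positive power of g has a fixed point, so does g.*
2. *If g belongs to a group of links with identity E, then g ∩ E ≠ ∅.*

*Proof.* For (1), apply (S) with S = S′ the set of elements of a closed g-path.

For (2), let gⁿ = E and take a g-path a₁,…,a₂ₙ. Put S = {a₁,…,aₙ} and S′ = {aₙ₊₁,…,a₂ₙ}. For i<j, the pair (aᵢ,aⱼ) lies in g if j−i ≡ 1 (mod n), and in E if j−i ≡ 0 (mod n). So (S) applies to both g and E. ∎

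A *network* is a loopless undirected multigraph with a sort at each node and a link R_e on each oriented edge e. The link goes between the sorts of the endpoints, and the reverse edge ē carries the converse link. A *solution* assigns to each node an element of its sort so that all links are satisfied. The link R_w of a walk w is the product of the links of its edges.

**Proposition 7 (cycle criterion).** *A finite network has a solution if R_w has a fixed point for every closed walk w.*

*Proof.* Take a counterexample N with the fewest nodes plus edges. It is connected and has at least one edge. It has no node of degree one, since a solution of the rest would extend to that node. It is not a cycle, since a fixed point of the walk around the cycle would give a solution. So all degrees are at least two, and N has more edges than nodes.

By minimality, deleting any edge leaves a solvable network. For an oriented edge e from x to y, define

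$$\beta_e=\{(h(x),h(y)) : h \text{ is a solution of } N-e\}.$$

This is a link, and reversing e gives its converse. For a walk w, let β_w be the product of these links.

Call a walk *reduced* if no edge is immediately followed by its reverse. An *e-lollipop* is a reduced walk that starts with e and ends with ē.

*Step 1: every oriented edge e has a lollipop.* We claim that the component of N−e containing the head of e has a cycle. If N−e is connected, it has at least as many edges as nodes. Otherwise that component has an edge and at most one leaf, so it is not a tree. Now follow e, take a shortest path to the cycle, go round it, and return the same way.

*Step 2: every e has a lollipop p such that β_p has a fixed point.* Let f ≠ e be another edge leaving the tail of e. Fix an e-lollipop p₀ and an f-lollipop q.

Let 𝒲 be the set of reduced walks that start with e and end with f̄. It contains p₀q and is closed under concatenation. So 𝒮 = {β_w : w ∈ 𝒲} is a finite semigroup. Choose an idempotent E = β_u in its minimal ideal, with u ∈ 𝒲. Then H = E𝒮E is a group with identity E.

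The walk p = u p₀ ū is an e-lollipop, and so is its reverse. Put P = β_p and Q = β_q. Then

$$EP=P=PE^\circ,\qquad EP^\circ=P^\circ=P^\circ E^\circ .$$

The walks $pqu$, $\bar pqu$ and $p\bar qu$ lie in 𝒲. Hence PQE, P°QE and PQ°E lie in H. Choose g, k ∈ H with

$$P^\circ QE=g\,PQE,\qquad k\,PQ^\circ E=E .$$

Put Y = P°k°, so that EY = Y. The converse of the second equation gives E°QEY = E°. Thus PQEY = P and P°QEY = P°. Multiplying the first equation on the right by Y yields

$$P^\circ=gP .$$

By Lemma 6(2), choose (a,b) ∈ g ∩ E. Choose c with (b,c) ∈ P. Then (a,c) ∈ gP ∩ EP = P° ∩ P. So P² has a fixed point, and by Lemma 6(1) so does P.

*Step 3: N has a solution.* Take two different edges leaving one node, and concatenate their lollipops from Step 2. This gives a closed walk e₁…eₙ whose β-link has a fixed point. Cyclically consecutive edges of this walk are different as undirected edges.

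Unpacking the fixed point gives solutions hᵢ of N−eᵢ such that hᵢ and hᵢ₊₁ agree at the head of eᵢ, with indices modulo n. Put S_x = {h₁(x),…,hₙ(x)} for each node x.

Let d be an oriented edge from x to y. Every hᵢ(x) has an R_d-successor in S_y:

- If d is neither eᵢ nor its reverse, take hᵢ(y).
- If d = eᵢ, then hᵢ(x) = hᵢ₋₁(x), and hᵢ₋₁ satisfies d.
- If d is the reverse of eᵢ, use hᵢ₊₁ in the same way.

By (S), the map x ↦ r(S_x) solves N. This is a contradiction. ∎

### 3.3 A parity game

Let A be a finite structure. Positions of the game are pairs (a,O), where a ∈ A and O is an orbit of elements of B. A round has three moves.

1. Adam picks a relation R, a tuple t ∈ R^A and an index i with tᵢ = a.
2. Eve picks an orbit O′ ⊆ R^B with prᵢO′ = O.
3. Adam picks j ≠ i. The new position is (tⱼ, prⱼO′).

Move 2 outputs the link {(cᵢ,c) : c ∈ O′}, and move 3 outputs {(c,cⱼ) : c ∈ O′}. A player who cannot move loses. Adam wins an infinite play if some suffix of the output can be cut into blocks that all have the same product, and this product has no fixed point. This is an ω-regular condition depending only on B.

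**Proposition 8.**

1. *If h: A → B is a homomorphism, then Eve wins from (a, orbit of h(a)).*
2. *Suppose A is connected and Eve wins from (a,O). Then there are a cover A′ of A, a homomorphism h: A′ → B, and an element a′ over a with h(a′) ∈ O.*

*Proof.* (1) Eve always plays the orbit of h(t). Suppose a suffix of the output is cut into blocks of product g. Two cuts occur at the same element or tuple of A. Its h-image is a fixed point of a power of g, and Lemma 6(1) applies.

(2) Fix a positional winning strategy in the product of the game with a deterministic parity automaton. Let T be the tree of partial plays consistent with it, keeping the initial position and the stages just after moves 2 and 3.

With the output links, T is a possibly infinite network of bounded degree. Each node lies over an element or a tuple of A. Each also has a *state*, namely its position in the finite product game.

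If z′ is a proper descendant of z with the same state, the link from z to z′ has a fixed point. Otherwise Adam would win by repeating that segment forever.

*Claim: there is M such that no walk in T consists of M consecutive blocks with the same fixed-point-free product.*

Let x₀,…,x_M be the block boundaries of a walk whose blocks all have product g. The link of a walk in a tree contains the link of the simple path between its ends, because RR° contains the identity for every link R. By Lemma 6(1), it suffices to find two boundaries joined by a simple path whose link has a fixed point. This is immediate if two boundaries coincide, so assume they are distinct, and mark them.

Descend from the root, always entering a child subtree with the most marked nodes. If nodes have at most d children, a count of n marked nodes falls to no less than (n−1)/d. So, for large M, the count drops at many nodes z of the branch. For each such z, pick a marked node x that is z itself or lies below a child off the branch.

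By pigeonhole, two of these nodes z, z′ have the same state and the same link α down to their marked nodes x, x′. The simple path from x to x′ has link α°sα, where s is the link from z to z′. Since s contains the identity, so does α°sα. This proves the claim.

We now fold T, in the spirit of [Boj]. The words consisting of M blocks with the same fixed-point-free product form a regular language. Fix a deterministic automaton for it. For a node x of T, let D(x) be the set of automaton states reached by reading walks that end at x, including the empty walk. By the claim, no D(x) contains an accepting state.

Identify nodes that lie over the same element or tuple and have the same sort and the same set D. Keep one edge for each link that occurs between two classes. This gives a finite network, which is loopless because every edge joins an element class to a tuple class.

By induction on length, reading any walk in this network leads to a state in the set D of its last node. Apply this to w^M for a closed walk w. It follows that R_w has a fixed point. So Proposition 7 gives a solution h.

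Let A′ consist of the classes lying over elements. Declare a tuple to be in R if it projects into R^A and h maps it into R^B. Then h is a homomorphism A′ → B.

To check the lifting property, let x lie over tᵢ, where t ∈ R^A. Adam may play (R,t,i) at any node in the class x. Eve's answer gives a class y with h(y) ∈ R^B and h(y)ᵢ = h(x). For each j ≠ i, Adam's reply j gives a class xⱼ over tⱼ with h(xⱼ) = h(y)ⱼ. Together with x, these classes form the required lift.

The projection is surjective because A is connected. Take a′ to be the class of the root. ∎

**Proof of Theorem 1.** Apply Proposition 8 and (D) to each component. Then A maps to B if and only if, for every a ∈ A, Eve wins from (a,O) for some O. The product game is first-order interpretable in A and has a fixed number of priorities. Now apply (T3). ∎

**Proof of Theorem 2.** The implication (2)⇒(1) is standard. Assume (1). Add a unary predicate U and put

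$$K=\{(G,U) : (G,u)\notin L \text{ for all } u\in U\}.$$

This class is nonempty, GSO-definable and closed under inverse homomorphisms. Invariance makes it closed under disjoint unions. So K = CSP(B) for an ω-categorical B, by (T2). A covering map is a surjective two-way bisimulation respecting U, so (D) holds.

We claim that (G,v) ∉ L if and only if Eve wins the game on (G,∅) from (v,O) for some orbit O ⊆ U^B. We may assume that G is connected.

If (G,v) ∉ L, then (G,{v}) maps to B, and Proposition 8(1) applies. Conversely, Proposition 8(2) gives a cover G′ and a vertex v′ over v such that (G′,{v′}) maps to B. Then (G′,v′) ∉ L, so (G,v) ∉ L by invariance.

The product game is the acceptance game of an alternating parity automaton. In a state with orbit O, it requires ¬p for every proposition p with O ⊄ p^B. For each edge relation and direction, it requires a box applied to the disjunction of Eve's options. By (T3), the complement of L is therefore defined using only negated propositions, constants, ∧, ∨, boxes and fixed points. Dualising gives (2). ∎

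## 4. Proof of Theorem 3

Graded μ-calculus formulas translate into MSO and are invariant. For the converse, let L be GSO-definable and invariant, and write ∼ for counting bisimilarity.

Lemmas 9, 10 and 13 supply the missing counting bound. Lemmas 11 and 14 adapt the small-profile and extremal-element arguments of [CDK].

### 4.1 Parallel edges

Suppose a multigraph has m(u,w) ≤ k edges from u to w, for all u and w. It is counting bisimilar to its *blow-up*. This is the simple graph on pairs (u,i), 1 ≤ i ≤ k, with an edge from (u,i) to (w,j) whenever j ≤ m(u,w). So L extends uniquely to an invariant class of multigraphs.

**Lemma 9.** *For an invariant GSO-definable class of simple graphs, or of multigraphs, there is c with the following property. Among any c edges leaving a vertex u, there is one whose deletion does not affect membership. For multigraphs, it can be chosen so that its duplication does not affect membership either.*

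*Proof.* Keep one copy of u. Give each non-loop edge leaving u a private copy of G−u, retaining all edges into u. If the root is not u, give it a private copy too. The result is counting bisimilar to G, and is simple if G is.

Each edge leaving u now determines a subgraph attached only at u. For large c, many of the c subgraphs have the same type. By (T4), deleting or duplicating one of them does not affect membership. The result is counting bisimilar to G with the corresponding edge deleted or duplicated. ∎

**Lemma 10.** *The extension of L to multigraphs is GSO-definable.*

*Proof.* Suppose m(u,w) ≥ c. In the blow-up, apply Lemma 9 at each copy of u in turn, deleting one edge into the copies of w. The result is counting bisimilar to the multigraph with m(u,w) lowered by one.

So multiplicities may be capped at c. The c-fold blow-up of the capped multigraph is an MSO transduction of incidence structures, and (T4) applies. ∎

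From now on we work with multigraphs, and c is the constant of Lemma 9 for them.

### 4.2 Grammars

A *piece* is a finite multigraph with an *entry* and a list of *exits*. Exits are uncoloured and have no outgoing edges. The *trivial piece* is a single exit that is also the entry.

A *grammar* has finitely many *kinds*. Each kind has a colour and finitely many *ports*. Each port offers a set of pieces, and there is also a set of *start pieces*. All exits are labelled by kinds. An *instance* is built as follows.

- Take finitely many vertices, called *hubs*, each with a kind and its colour.
- Take a start piece. Its entry is the root.
- For each hub and each port of its kind, add a fresh offered piece and an edge from the hub to its entry.
- Identify every exit with some hub of its kind.

A grammar is *sound* if all its instances lie in L.

We can *eliminate* a set Z of kinds. Replace each offered or start piece by all pieces assembled from it using only hubs of kinds in Z. Exits of the other kinds stay open, and we keep only hubs obtained by following exit identifications from the initial piece.

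Elimination preserves the set of instances up to ∼. New instances are old instances. An old instance becomes a new one when each remaining piece gets private copies of the eliminated hubs it uses, together with their pieces.

**Lemma 11.** *There is b such that, in any instance, the exits of any given piece H can be reattached to at most b of their present targets without affecting membership.*

*Proof.* If the entry is an exit, all other exits are unreachable and the claim is clear. Otherwise let h be the entry. Let X be the instance with all edges of H, and all its non-exit vertices except h, removed.

For each exit of H, with target y, attach a private copy of X to H, gluing y to that exit and h to h. Glue one more copy at h to hold the root. The result is counting bisimilar to the instance.

Choose one target for each type of (X,y,h) that occurs. Replace each copy by the copy for the chosen target of its type. By (T4), membership is unchanged. The new graph is counting bisimilar to the reattached instance. ∎

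The *profile* of a set P of pieces is the set of types of pieces with at most b exits that arise from members of P by merging exits. There are finitely many profiles.

**Corollary 12.** *Let a sound grammar offer P at a port or at the start, with all exits of one kind. Additionally offering P′, with exits of that kind, preserves soundness if the profile of P′ is contained in that of P.*

*Proof.* In a new instance, apply Lemma 11 to each P′-piece in turn. Then replace each by a merged P-piece of the same type. This gives an old instance with the same membership. ∎

**Lemma 13.** *If a kind has at least c ports offering the same set, adding one more such port does not affect soundness.*

*Proof.* To convert instances in either direction, apply Lemma 9 at each hub of that kind in turn. Delete or duplicate the chosen edge together with its piece. ∎

A *table* is a grammar with one kind. Write P₀ for its start set and P_e for the set at port e. Order tables with the same colour and ports by componentwise inclusion. An instance uses finitely many pieces, so by Zorn's lemma every sound table extends to a maximal sound one.

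By Corollary 12, each component of a maximal sound table is *closed*: it contains every piece whose profile is contained in its own. There are finitely many closed sets.

The *signature* of a table with closed components records its colour, its start set, and the number of ports offering each closed set, capped at c+1. There are finitely many signatures. By Lemma 13, the signature determines soundness. It also determines maximality, since it suffices to try enlarging one component to a larger closed set.

### 4.3 Paths suffice

A *labelling* of G assigns to each vertex v a maximal sound table 𝐏(v). Its colour is that of v, and its ports are the edges leaving v. We require the start set at the root to contain the trivial piece.

For a finite labelled G and a set F of edges, define a grammar 𝒢_F whose kinds are the vertices of G:

- Port e of v offers P_e(v), with exits of kind v.
- If e ∈ F, it also offers the trivial piece whose kind is the target of e.
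- The start pieces are those of all the sets P₀(v), each with exits of kind v.

When F contains all edges, G is an instance of 𝒢_F.

**Lemma 14.** *Suppose 𝒢_F is sound whenever F contains exactly one edge leaving each non-leaf. Then G ∈ L.*

*Proof.* We show by induction on |F| that 𝒢_F is sound whenever F contains at least one edge leaving each non-leaf. The base case is the hypothesis.

Suppose F contains several edges leaving v. Eliminate all kinds but v from 𝒢_F. This gives a table 𝐐 ⊇ 𝐏(v), with Q_e = P_e(v) for e ∉ F.

Let e ∈ F leave v, and let F_e be F without the other edges leaving v. By induction, 𝒢_{F_e} is sound. Eliminating all kinds but v from it gives the table with start set Q₀, with Q_e at e, and with P_d(v) at every other port d. Maximality of 𝐏(v) forces Q₀ = P₀(v) and Q_e = P_e(v).

This holds for every such e, so 𝐐 = 𝐏(v). Hence 𝒢_F is sound. ∎

A maximal path in a labelled graph spells a word over a finite alphabet. An edge e leaving v contributes the letter (signature of 𝐏(v), P_e(v)). A final leaf contributes its signature.

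A finite word of this form, or a lasso presenting xy^ω, determines a *path grammar*. It has one kind per position, with ports prescribed by the signature and offering pieces whose exits have that same kind. One port with the letter's distinguished set also offers the trivial piece of the next kind. The start set is that of the first letter. By Lemma 13, it does not matter whether we use capped or actual port counts.

Soundness of a lasso depends only on the word xy^ω. Indeed, any two presentations have a common unrolling. Instances of an unrolled lasso are instances of the original. Conversely, an instance of the original lifts, up to ∼, by copying each hub and its pieces once for every position above its kind.

**Lemma 15.** *There is a regular language Ω of finite and infinite words that contains a finite or ultimately periodic path word exactly when its path grammar is sound.*

*Proof.* Treat each first letter separately. For the rest of the word, put x ≈ x′ if exchanging the factors x and x′ never affects soundness, whether in a finite word or in either part of a lasso. This is a congruence on nonempty words of edge letters.

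To see that it has finite index, eliminate the kinds of a factor x. If x is the whole cycle, first double the cycle and treat one copy at a time. Elimination replaces the trivial piece entering x by a set Π(x) depending only on x, whose exits all have the kind following x. By Corollary 12, the profile of Π(x) determines the class of x.

The finite part of Ω is therefore regular. For the infinite part we use the standard construction from [Wi]: take the union of the languages [x][y]^ω over the sound words xy^ω. An ultimately periodic word in [x][y]^ω has two cuts at the same phase of its period. So it equals x′y′^ω with x′ ≈ xyⁱ and y′ ≈ yʲ for some i ≥ 0 and j ≥ 1. It is therefore sound. ∎

Call a labelling a *certificate* if every maximal path, from every vertex, spells a word of Ω. We show that **a finite G lies in L if and only if its unravelling has a certificate.**

Suppose G ∈ L. Begin with the grammar whose kinds are the vertices of G and which offers only the trivial pieces describing its edges and root. Its instances are counting bisimilar to G, so it is sound.

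For each v in turn, eliminate the other kinds and extend the resulting table to a maximal sound table 𝐏(v). Add the pieces of 𝐏(v) to the uneliminated grammar. Soundness is preserved, because elimination now yields exactly 𝐏(v).

At the end we have a labelling for which every 𝒢_F is sound. So all finite maximal paths and all ultimately periodic paths spell words of Ω. Since G is finite and Ω is regular, all maximal paths do. Pull this certificate back to the unravelling.

Conversely, suppose the unravelling has a certificate. It is a winning strategy in a finite game on G with an ω-regular winning condition, in which Eve picks tables and Adam picks edges. By (T3), Eve has a finite-memory winning strategy. The reachable part of the product of G with this memory is a finite graph G′ ∼ G with a certificate.

Let F contain exactly one edge leaving each non-leaf of G′. Every instance of 𝒢_F is, up to unreachable parts, an instance of the path grammar of one F-path. That grammar is sound by Lemma 15. Lemma 14 gives G′ ∈ L, so G ∈ L.

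Finally, the existence of a certificate is MSO-definable on trees. Guess at each node its signature and the closed set of its incoming edge. Check the capped counts and the regular path condition. Now (T5) gives the required graded μ-calculus formula. ∎

## 5. Proof of Theorem 4

A *fractional perfect matching* assigns nonnegative weights to edges, with total weight one at each vertex. Consider the property:

> The component of the distinguished vertex has maximum degree at most three and has a fractional perfect matching.

**It is MSO-definable.** By the Birkhoff–von Neumann theorem, a fractional perfect matching yields a permutation f of the vertices with f(x) adjacent to x. Conversely, such an f yields a fractional perfect matching: each x contributes weight ½ to the edge from x to f(x).

With degree at most three, there is a 10-colouring in which distinct vertices at distance at most two get different colours. MSO can guess such a colouring and describe f by recording at x the colour of f(x).

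**It is invariant.** We use the familiar averaging argument for equitable partitions. Let two connected pointed graphs be counting bisimilar, and classify their vertices by unravelling. Both graphs have the same classes. A vertex of class i has the same number dᵢⱼ of neighbours of class j in either graph, so the degree condition transfers.

Given a fractional perfect matching of one graph, let wᵢⱼ be the average weight of an edge between classes i and j. Then Σⱼ dᵢⱼwᵢⱼ = 1 for all i. So these weights give a fractional perfect matching of the other graph.

**It is not definable in the graded μ-calculus.** For n,m ≥ 1, put

$$V_i=\{0,1\}^{m+i}\quad(0\le i\le n),\qquad V_{n+i}=\{0,1\}^{m+n-i}\quad(0\le i\le m).$$

The graph G_{n,m} has disjoint layers

$$V_0^+,\ V_1^-,\ V_1^+,\ \dots,\ V_{n+m-1}^+,\ V_{n+m}^-,$$

each a copy of the indicated set. Its edges are as follows.

- For 0 < i < n+m, join the two copies of each x ∈ Vᵢ.
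- For 1 ≤ i ≤ n, join x ∈ V⁺ᵢ₋₁ to x0 and x1 in V⁻ᵢ.
- For i > n, join x ∈ V⁺ᵢ₋₁ to the word in V⁻ᵢ obtained by deleting its first letter.

Distinguish any vertex of V₀⁺. The graph is connected, has degree at most three, and is bipartite with sides + and −. The sizes of the sides differ by 2ᵐ−2ⁿ. So there is no fractional perfect matching when n ≠ m.

When n = m, spread total weight 2ⁿ evenly over the edges between V⁺ᵢ₋₁ and V⁻ᵢ, for each i. Each copy of a word in Vᵢ receives weight 2ⁿ/|Vᵢ| ≤ 1, with equality in the two end layers. Put the remaining weight on the edge joining its two copies. Thus G_{n,m} has the property exactly when n = m.

All vertices in a layer have the same number, at most two, of neighbours in each adjacent layer. Hence every graded μ-calculus sentence is constant on layers and can be evaluated on the path of layers labelled with these numbers. That labelled path is MSO-interpretable in the word aⁿbᵐ, using two layers per letter.

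By Büchi's theorem, a formula defining the property would therefore make {aⁿbⁿ : n ≥ 1} regular. This is impossible. ∎
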